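# Transcendence and algebraic independence of Goss $L$-values of tensor products of Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang expressed Rankin–Selberg type convolutions of Goss $L$-series at $s=0$ through regulators and class modules. We give a closed determinant formula for their values at every integer $s\ge0$, in every rank, and prove that these values are algebraically independent. Algebraic independence holds for all tensor products and symmetric powers of Drinfeld modules of rank at least two over $\mathbb F_q(\theta)$. We also prove that the Taelman $L$-value of every abelian $t$-module over a finite extension of $\mathbb F_q(\theta)$ is transcendental, and deduce a conjecture of Ye.

## 1. Introduction

### 1.1 Setting

Let $q$ be a power of a prime $p$. Put $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$, with $|\theta|=q$. Let $\mathbb C$ be the completed algebraic closure of $K_\infty$, and let $\bar K\subset\mathbb C$ be the algebraic closure of $K$.

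Let $\mathbb T\subset\mathbb C[[t]]$ be the Tate algebra of the closed unit disc. The twist $f^{(i)}$ raises the coefficients of $f$ to the power $q^i$. The Anderson–Thakur function $\omega\in\mathbb T^\times$ satisfies $\omega^{(1)}=(t-\theta)\omega$, and $\tilde\pi=-\omega^{(1)}(\theta)$ is the Carlitz period.

A *motive* over a finite extension $E$ of $K$ means an effective $t$-motive. It is a free $E[t]$-module $M$ of rank $r\ge1$ with a Frobenius-semilinear operator $\tau$ whose matrix $\Phi$, defined on a basis by $\tau\mathbf m=\Phi\mathbf m$, has determinant in $E^\times(t-\theta)^d$. The motive $M(s)$ has matrix $(t-\theta)^s\Phi$.

We call $M$ *positive* if, for some $m$, all entries of $(\Phi^{(m-1)}\cdots\Phi^{(1)}\Phi)^{-1}$ have negative degree in $t$. This forces $d\ge1$. Motives of abelian $t$-modules are positive (§4). For positive $M$ and integers $s\ge0$, put
$$L(M^\vee,s)=\prod_{\mathfrak p}\det\bigl(1-\tau^{-\deg\mathfrak p}\mid M(s)\bmod\mathfrak p\bigr)^{-1}\Big|_{t=\theta}\in K_\infty^\times .$$
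The product is over the finite primes of good reduction. Each factor lies in $K^\times$, so changing finitely many factors does not affect transcendence or algebraic independence.

### 1.2 Previous results

Let $\phi,\psi$ be Drinfeld modules over $A$ of ranks $2\le r\le\ell$ with everywhere good reduction. Huang [Hu] defined three multiple Dirichlet series and identified them with the following quotients, which we take as their normalisation:
$$
\begin{aligned}
L(\boldsymbol\mu_\phi\times\boldsymbol\mu_\psi,s)&=\begin{cases}L((\phi\otimes\psi)^\vee,s)/L(A,\chi_\phi\chi_\psi,rs+2)&(r=\ell),\\ L((\phi\otimes\psi)^\vee,s)&(r<\ell),\end{cases}\\
L(\tilde{\boldsymbol\mu}_\phi,s)&=L((\operatorname{Sym}^2\phi)^\vee,s)/L(A,\chi_\phi^2,rs+2),\\
L(\hat{\boldsymbol\mu}_\phi,s)&=\begin{cases}L((\wedge^2\phi)^\vee,s)/L(A,\chi_\phi,rs/2+1)&(r\text{ even}),\\ L((\wedge^2\phi)^\vee,s)&(r\text{ odd}).\end{cases}
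\end{aligned}\tag{1}
$$
The last two assume $p\ne2$. Each character $\chi$ here has the form $\chi(f)=\zeta^{\deg f}$ with $\zeta\in\mathbb F_q^\times$. Thus $L(A,\chi,n)$ is the $L$-value at $0$ of the rank one motive with $\Phi=\zeta^{-1}(t-\theta)^n$.

Using Fang's class formula [Fa], Huang wrote each numerator at $s=0$ as a regulator times the order of a class module. He computed the regulators when $\phi=\psi$ has rank two and its middle coefficient has small degree.

The strongest related results known to me are the following.

* **Formulas.** Taelman's class formula [Ta] was extended in [Fa], [ANT22] and [CGL]. Anglès, Ngo Dac and Tavares Ribeiro [ANT20] expressed the $L$-values of a large class of $t$-modules as determinants of logarithms, up to $K^\times$. For a single Drinfeld module, Gezmiş and Green [GG] obtained determinant formulas up to $K^\times$, made exact for constant coefficients and $s\le q-1$.
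* **Transcendence.** After Chang, El-Guindy and Papanikolas [CEP], Gezmiş and Namoijam [GN] treated Drinfeld modules over $K$ and, under good reduction, their $(r-1)$-st exterior powers. Ye [Ye] treated Artin twists of Drinfeld modules over $K$, and conjectured the same over all finite extensions [Ye, Conjecture 1.3]. The general question for Taelman $L$-values is Problem 4.1 of [ANT20]; see [GN, Remark 1.2].
* **Algebraic independence.** Chang and Yu [CY] determined the relations among Carlitz zeta values. Other rank one situations are treated in [LP] and [GND].

### 1.3 New results

**Theorem 1 (algebraic independence).** Let $\phi_1,\dots,\phi_k$ be Drinfeld modules over $K$, with ranks $r_i$ and motive matrices $\Phi_i$. Let $S$ be a polynomial representation of the algebraic group $\prod\mathrm{GL}_{r_i}$ over $\mathbb F_q$. Assume that $S$ is homogeneous in each factor and nontrivial on $\prod\mathrm{SL}_{r_i}$. Let $M$ be the motive with matrix $S(\Phi_1,\dots,\Phi_k)$. Then
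$$L(M^\vee,0),\quad L(M^\vee,1),\quad L(M^\vee,2),\quad\dots$$
are algebraically independent over $\bar K$.

Moreover, the values with $s\ge1$ are algebraically independent over the field generated by $\bar K$, $L(M^\vee,0)$, the periods and quasi-periods of the $\phi_i$, and the $L$-values of all positive rank one motives over $K$.

This covers $\phi_1\otimes\dots\otimes\phi_k$ whenever some $r_i\ge2$. For $\phi$ of rank $r\ge2$, it covers $\operatorname{Sym}^n\phi$ for $n\ge1$ and $\wedge^n\phi$ for $1\le n<r$. There is no condition on the characteristic, the reduction or the endomorphisms. To my knowledge the result is new even for a single Drinfeld module. The nontriviality condition cannot be dropped, since Carlitz zeta values satisfy $\zeta_A(pn)=\zeta_A(n)^p$.

**Corollary 2.** For each of the three series (1), with $r\ge3$ in the last, the values at $s=0,1,2,\dots$ are algebraically independent over $\bar K$.

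For $r=2$ the last series is identically $1$.

**Theorem 3 (transcendence).** Let $M$ be a positive motive over any finite extension $E$ of $K$. Then $L(M^\vee,s)$ is transcendental over $K$ for every $s\ge0$. The same holds for its twist by any Artin representation $\rho:\operatorname{Gal}(E^{\rm sep}/E)\to\mathrm{GL}_n(\bar{\mathbb F}_q)$.

In particular, the Taelman $L$-value of every nonzero abelian $t$-module over $O_E$ is transcendental, and Ye's conjecture holds.

Here "abelian" means that the motive over $E$ is finitely generated over $E[t]$. Neither purity nor uniformizability is assumed.

Both theorems rest on an exact formula. Let $M$ be a motive over $K$. Write $\Phi=\Phi(t,\theta)$, and put
$$G(t,x)=\Phi(t,x)^{-1},\qquad G^{[m]}(t,x)=G(t,x)G(t,x^q)\cdots G(t,x^{q^{m-1}}).$$
Dividing the basis by $f\in A$ multiplies $G$ by $f(x)^{q-1}$. So we may assume that $G$ has entries in $\mathbb F_q[t,x,(t-x)^{-1}]$. Abbreviate $G(x)=G(\theta,x)$, and put
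$$L(G,T)=\prod_f\det\bigl(1-T^{\deg f}G^{[\deg f]}(\xi_f)\bigr)^{-1}\in K[[T]],$$
where $f$ runs over the monic primes of $A$ and $\xi_f$ is a root of $f$.

If $M$ is positive, some $G^{[m]}$ has entries in $t^{-1}\mathbb F_q[x][[t^{-1}]]$. The eigenvalues of $G^{[\deg f]}(\xi_f)$ then have absolute value at most $q^{-\deg f/m}$. Hence the product converges uniformly for $|T|\le1$, and $L(G,1)\ne0$. This value is $L(M^\vee,0)$ up to finitely many Euler factors, with equality for bases having everywhere good reduction.

Choose integers $a$ and $N\ge0$ such that $G(x)=O(x^a)$ at infinity and $(q-1)(N+1)>a$. Let $\operatorname{pp}_\xi$ denote the polar part at $x=\xi$. Define
$$\mathcal P=\{\operatorname{pp}_\theta(Gv):v\in K[x]^r\},\qquad \mathcal Q=\bigoplus_{j=1}^NK^rx^{-j}.$$
These spaces have dimensions $d$ and $rN$. If $h(x)$ vanishes at infinity, let $[h]$ be the sum of the terms $x^{-1},\dots,x^{-N}$ of its expansion there. Put
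$$\operatorname{Li}_T(h)=\sum_{m\ge0}T^m\,G^{[m]}(x)\,(h-[h])(x^{q^m}).$$

**Theorem 4 (closed formula).** The series $L(G,T)$ is entire. For every $T\in\mathbb C$ it equals $\det\Delta_T$, where $\Delta_T$ is the endomorphism of $(\mathcal P\oplus\mathcal Q)\otimes\mathbb C$ given by
$$\Delta_T(u,b)=\bigl(\operatorname{pp}_\theta\operatorname{Li}_T(h),\ [h]\bigr),\qquad h=u+b-T\operatorname{pp}_0\bigl(G(x)b(x^q)\bigr).$$

The formula contains no class module, unit module or undetermined rational factor.

**Example.** For $\phi_t=\theta+\kappa_1\tau+\dots+\kappa_r\tau^r$ over $A$, the matrix $G_\phi$ has first row $(\kappa_1(x),\dots,\kappa_r(x))/(t-x)$, ones on the subdiagonal, and zeros elsewhere. For $L((\phi\otimes\psi)^\vee,s)$, take
$$G=(t-x)^{-s}G_\phi\otimes G_\psi,\qquad d=r+\ell+r\ell s,\qquad a=D_\phi+D_\psi-2-s,$$
where $D_\phi=\max(1,\deg\kappa_1,\dots,\deg\kappa_r)$. If $D_\phi+D_\psi\le q+s$, we can take $N=0$, and then
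$$L((\phi\otimes\psi)^\vee,s)=\det\Bigl(u\mapsto\operatorname{pp}_\theta\sum_{m\ge0}G^{[m]}(x)u(x^{q^m})\ \Big|\ \mathcal P\otimes K_\infty\Bigr).$$
With general $N$, Theorem 4 evaluates every numerator and denominator in (1).

**Sources of the methods.** Section 2 starts from Dwork's trace formula, whose characteristic $p$ form is familiar from [An00] and [Ta]. It then uses the classical Weinstein–Aronszajn device for finite rank perturbations. Section 4 develops the idea of tractable coordinates, which goes back to Yu [Yu]. The use of torus weights to separate additive relations in §7 follows an idea of [CY].

## 2. Proof of the closed formula

**Lemma 5.** Let $G\in\operatorname{Mat}_r(\mathbb C[x])$ have degree at most $(q-1)n$, and define $L(G,T)$ as above. Let $\bar U$ act on $\bigoplus_{j=1}^n\mathbb C^rx^{-j}$ by sending $v$ to $G(x)v(x^q)$ and discarding all other powers of $x$. Then $L(G,T)=\det(1-T\bar U)$.

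*Proof.* Treat the coefficients of $G$ as indeterminates over the Witt ring $W(\mathbb F_q)$, and replace each $\xi_f$ by its Teichmüller lift. The map $v\mapsto G(x)v(x^q)$ preserves polynomials. It also preserves the span of the $x^{-j}$ with $j>n$. Therefore $\operatorname{tr}\bar U^m$ is the sum of the traces of the coefficients of $x^{(q^m-1)j}$ in $G^{[m]}$, for $j\ge1$.

Orthogonality of roots of unity gives
$$\sum_{\xi^{q^m}=\xi}\operatorname{tr}G^{[m]}(\xi)=(q^m-1)\operatorname{tr}\bar U^m+q^m\operatorname{tr}G(0)^m.$$
Multiply by $T^m/m$, sum over $m$ and exponentiate:
$$L(G,T)=\frac{\det(1-T\bar U)}{\det(1-qT\bar U)\,\det(1-qTG(0))}.$$
Reduce modulo $p$ and specialise the coefficients. ∎

We use Serre's Fredholm theory [Se]. For a completely continuous operator $u$, the series $\det(1-Tu)$ is entire and depends continuously on $u$. Its zeros are the reciprocals of the nonzero eigenvalues. Determinants are multiplicative for products and block triangular operators, and $\det(1-Tu)(1-Tu)^{-1}$ is entire.

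*Proof of Theorem 4.* **Step 1.** Fix $\varrho\in|\mathbb C^\times|$ with $|\theta|^{1/q}<\varrho<|\theta|$. Let
$$\mathcal H=\Bigl\{\sum_{j\ge1}v_jx^{-j}:\ v_j\in\mathbb C^r,\ |v_j|\varrho^{-j}\to0\Bigr\}.$$
For $v\in\mathcal H$, let $Uv$ be the negative part of the Laurent expansion of $G(x)v(x^q)$ on $|x|=\varrho$. The substitution $x\mapsto x^q$ is completely continuous on $\mathcal H$, so $U$ is too.

The Taylor polynomials of $G$ converge to $G$ uniformly on $|x|\le\varrho$. For such a polynomial, the corresponding operator strictly raises the order of vanishing at infinity once that order exceeds $n$. Its Fredholm determinant is therefore the determinant in Lemma 5. Passing to the limit coefficientwise gives
$$L(G,T)=\det(1-TU\mid\mathcal H).$$

**Step 2.** Extend scalars in $\mathcal P$ and $\mathcal Q$ to $\mathbb C$. View $\mathcal B=\mathcal P\oplus\mathcal H$ as a space of meromorphic functions on $|x|\ge\varrho$. Define
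$$Jv=G(x)\,(v-[v])(x^q).$$
The function $(v-[v])(x^q)$ lies in $\mathcal H$, because $|\theta|^{1/q}<\varrho$. If $v-[v]=O(x^{-j})$ with $j\ge N+1$, then $Jv=O(x^{a-qj})$, and $qj-a>j$.

Thus $J$ is a completely continuous endomorphism of $\mathcal B$ that strictly raises the order of vanishing at infinity. It has no nonzero eigenvalue. An entire function without zeros is constant, so $\det(1-TJ)=1$. For all $T$ we get
$$(1-TJ)^{-1}h=\sum_{m\ge0}T^mJ^mh=[h]+\operatorname{Li}_T(h).$$

**Step 3.** Write $\mathcal B=\mathcal P\oplus\mathcal Q\oplus\mathcal H'$, where $\mathcal H'=\{v\in\mathcal H:[v]=0\}$. For $b\in\mathcal Q$ we have $Ub=\operatorname{pp}_0(G(x)b(x^q))$. For $v\in\mathcal H'$ we have $Jv-Uv\in\mathcal P$. Define
$$C_T(u+b+v)=u+(1-TU)b+(1-TJ)v.$$
This operator is the identity on $\mathcal P$ and induces $1-TU$ on $\mathcal B/\mathcal P$. Consequently
$$L(G,T)=\det C_T=\det\bigl((1-TJ)^{-1}C_T\bigr).$$

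The last operator is the identity on $\mathcal H'$, so its determinant can be computed on $\mathcal B/\mathcal H'$. The map $v\mapsto(\operatorname{pp}_\theta v,[v])$ identifies this quotient with $\mathcal P\oplus\mathcal Q$. Its restriction to $\mathcal P\oplus\mathcal Q$ is $(u,b)\mapsto(u,[u]+b)$, which has determinant one. Its composite with $(1-TJ)^{-1}C_T$ is $\Delta_T$. ∎

## 3. Determinants of logarithms

A *real logarithm* of a motive $M$ over $K$ is a vector $y\in\mathbb T^r$ with coefficients in $K_\infty$ such that
$$g:=\Phi y-y^{(1)}\in K[t]^r.$$
Its *value* is $\lambda(y)=(y^{(1)}+g)(\theta)$. Convergence at $\theta$ is automatic; see §4.

Let $P$ be a $\delta\times r$ matrix over $K$ whose rows form a basis of the left kernel of $\Phi(\theta,\theta)$. If $M$ is positive, then $\delta\ge1$.

**Proposition 6.** Let $M$ be a positive motive over $K$.

(a) There are real logarithms $y_1,\dots,y_n$ and an $n\times n$ matrix $D(X)$ of polynomials over $K$ in the entries of an $r\times n$ matrix $X$, whose first $\delta$ rows are $PX$, such that
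$$L(M^\vee,0)\in K^\times\det D\bigl(\lambda(y_1),\dots,\lambda(y_n)\bigr).$$

(b) If $\Phi(\theta,\theta)=0$, there are real logarithms $y_1,\dots,y_r$ such that
$$L(M^\vee,0)\in K^\times\det\bigl(\lambda(y_1),\dots,\lambda(y_r)\bigr).$$

Part (b) is a version of the determinant theorem of [ANT20].

*Proof.* Put $\mathcal E=\mathcal P\oplus\mathcal Q$, over $K$. For $e\in\mathcal E$, let $h$ be as in Theorem 4 with $T=1$. Set $h^\flat=h-[h]$ and $\eta=\operatorname{Li}_1(h)$.

After scaling $e$ by a nonzero element of $A$, we can write $h^\flat=h^\flat(\theta,x)$ with
$$h^\flat(t,x)\in\mathbb F_q[t,x^{\pm1},(t-x)^{-1}]^r.$$
Since $\operatorname{pp}_\theta h^\flat\in\mathcal P$, the vector $\Phi(t,x)h^\flat(t,x)$ has no pole along $t=x$. It is therefore polynomial in $t$.

Consider
$$\eta(t,x)=\sum_{m\ge0}G^{[m]}(t,x)h^\flat(t,x^{q^m}).$$
On each of the regions $\{|t|\le1,\ |x|\ge|\theta|\}$ and $\{|t|\le|\theta|,\ |x|\ge|\theta|^q\}$, the $m$-th term is bounded by
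$$C^{m+1}|x|^{a(q^m-1)/(q-1)-(N+1)q^m},$$
which tends to zero. Hence $y_e(t)=\eta(t,\theta)$ is a real logarithm, with $g=\Phi(t,\theta)h^\flat(t,\theta)$. Writing $\Phi(x)=\Phi(\theta,x)$, we have
$$\lambda(y_e)=g(\theta)+\eta(\theta^q)=\bigl(\Phi(x)\eta(x)\bigr)\big|_{x=\theta}.\tag{2}$$

Choose $k\ge1$ such that $q^k$ is at least the order of the pole of $G$ at $\theta$. Iterating $\eta=h^\flat+G\eta(x^q)$ gives
$$\eta(x)=\sum_{m<k}G^{[m]}(x)h^\flat(x^{q^m})+G^{[k]}(x)\eta(x^{q^k}).$$
In characteristic $p$, we have $\eta(x^{q^k})-\eta(\theta^{q^k})=O((x-\theta)^{q^k})$. Thus
$$\operatorname{pp}_\theta\eta\in\mathcal P+\operatorname{pp}_\theta\bigl(G^{[k]}(x)\,\eta(\theta^{q^k})\bigr).\tag{3}$$
By the functional equation and (2), $\eta(\theta^{q^k})$ is an affine function of $\lambda(y_e)$ with coefficients in $K$. So are all coordinates of $\Delta_1e$.

Define $\pi:\mathcal P\to K^\delta$ by $\pi(u)=P(\Phi u)(\theta)$. For $v$ regular at $\theta$, we have $\pi(\operatorname{pp}_\theta(Gv))=Pv(\theta)$. Hence $\pi$ is onto, and (2) gives $\pi(\operatorname{pp}_\theta\eta)=P\lambda(y_e)$. Take the components of $\pi$ as the first coordinates on $\mathcal E$. Theorem 4 now gives (a).

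For (b), take $P=1$ and put $W=\{\operatorname{pp}_\theta(G^{[k]}v):v\in K^r\}$. We have
$$\pi\bigl(\operatorname{pp}_\theta(G^{[k]}v)\bigr)=G(\theta^q)\cdots G(\theta^{q^{k-1}})v.$$
So $\pi:W\to K^r$ is an isomorphism.

By (3), the map induced by $\Delta_1$ from $\mathcal E$ to $(\mathcal E/W)\otimes K_\infty$ takes values in $\mathcal E/W$. It is onto $\mathcal E/W$, because $\det\Delta_1\ne0$. Its kernel $\mathcal E_0$ therefore has dimension $r$. Up to $K^\times$, $\det\Delta_1$ is the determinant of $\pi\Delta_1:\mathcal E_0\to K_\infty^r$. A suitably scaled basis of $\mathcal E_0$ gives (b). ∎

## 4. Transcendence

An *effective system* is a pair $(\Theta,z)$ with
$$\Theta\in\operatorname{Mat}_n(\bar K[t]),\qquad\det\Theta\in\bar K^\times(t-\theta)^e,\qquad z\in\mathbb T^n,\qquad z^{(1)}=\Theta z.$$
Effective systems are closed under direct sums and tensor products. We use the criterion of Anderson, Brownawell and Papanikolas in the following form.

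**ABP criterion.** For an effective system, $z^{(1)}$ converges at $t=\theta$. If a row $Q_0$ over $\bar K$ satisfies $Q_0z^{(1)}(\theta)=0$, then there is a row $Q(t)$ over $\bar K[t]$ with $Q(\theta)=Q_0$ and $Qz^{(1)}=0$.

This is [ABP, Theorem 3.1.1 and Proposition 3.1.3], applied to $\tilde z=(\omega^{-e}z)^{(1)}$. Indeed, $\tilde z^{(-1)}=(t-\theta)^e\Theta^{-1}\tilde z$. The matrix here is polynomial, and its determinant is a constant times a power of $t-\theta$.

Let $\mathcal R$ be the set of all numbers $Q_0z^{(1)}(\theta)$, for all effective systems and all rows $Q_0$ over $\bar K$. Let $\mathfrak a\subset\mathcal R$ consist of those obtained with $Q_0\Theta(\theta)=0$. Direct sums and tensor products show that $\mathcal R$ is a $\bar K$-algebra and $\mathfrak a$ is an ideal.

**Lemma 7.** The ideal $\mathfrak a$ is proper. Hence every nonzero element of $\mathfrak a$ is transcendental.

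*Proof.* Suppose $Q_0z^{(1)}(\theta)=1$ and $Q_0\Theta(\theta)=0$. Apply the ABP criterion to $(z,1)$. We obtain a polynomial row $Q$ and a polynomial $b$ with
$$Qz^{(1)}=b,\qquad Q(\theta)=Q_0,\qquad b(\theta)=1.$$
The row $Q\Theta$ vanishes at $\theta$, so $Q\Theta=(t-\theta)Q'$ with $Q'$ polynomial. Thus $Q'z=b/(t-\theta)$ belongs to
$$\mathcal J=\bar K(t)\cap\sum_i\bar K[t]z_i.$$

This is a finitely generated $\bar K[t]$-module, so its elements have a common denominator. It is stable under $f\mapsto f^{(1)}$, because $z^{(1)}=\Theta z$. But the successive twists of $b/(t-\theta)$ have poles at the infinitely many points $\theta^{q^i}$. This is a contradiction. ∎

A real logarithm $y$ gives the effective system
$$\Theta=\begin{pmatrix}\Phi&-\Phi g^{(-1)}\\0&1\end{pmatrix},\qquad z=\begin{pmatrix}y+g^{(-1)}\\1\end{pmatrix},\qquad z^{(1)}(\theta)=\begin{pmatrix}\lambda(y)\\1\end{pmatrix}.\tag{4}$$
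Hence the entries of $\lambda(y)$ lie in $\mathcal R$, and those of $P\lambda(y)$ lie in $\mathfrak a$.

*Proof of Theorem 3.* Since $M(s)$ is positive, we may take $s=0$. If $E=K$, Proposition 6(a) shows that $L(M^\vee,0)\in\mathfrak a$. This value is nonzero, so it is transcendental.

**Finite extensions.** Let $p^b$ be the inseparable degree of $E/K$. Then $E$ is separable over $K'=\mathbb F_q(\theta')$, where $\theta'^{\,p^b}=\theta$. View $M$ as a $K'[t]$-module.

By separability, its base change to $\bar K$ is the direct sum of the conjugates of $M$. So its matrix satisfies the positivity condition and has determinant a constant times a power of $t-\theta'^{\,p^b}$. The Euler product is unchanged outside finitely many primes. Indeed, in both descriptions the factors above a prime $f$ multiply to $\det_{\mathbb F_q(t)}(1-\tau^{-1}\mid M\bmod f)^{-1}$.

Now substitute $t^{p^b}$ for $t$. This produces a positive motive over $K'$, with $\theta'$ in the role of $\theta$. It replaces the Euler product $\mathcal L(t)\in\mathbb F_q((1/t))$ by $\mathcal L(t^{p^b})$. The latter is transcendental over $\mathbb F_q(t)$ by the case already proved. Hence so is $\mathcal L(t)$.

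**Artin twists.** Suppose $\rho$ takes values in $\mathrm{GL}_n(\mathbb F)$, with $\mathbb F/\mathbb F_q$ finite. Regard it as an $\mathbb F_q$-linear representation. By Galois descent it corresponds to a motive $M_\rho$ with an invertible matrix independent of $t$. The motive $M\otimes M_\rho$ is positive.

Comparing Frobenius eigenvalues shows that, up to finitely many Euler factors, the $L$-value of $M\otimes M_\rho$ is the norm of the $\rho$-twisted value from $\mathbb F((1/\theta))$ to $K_\infty$. The norm of an algebraic element is algebraic. So the twisted value is transcendental. Ye's conjecture is the case where $M$ is the motive of a Drinfeld module.

**Abelian $t$-modules.** Let $M$ be the motive of an abelian $t$-module. By the Dieudonné–Manin classification, $M\otimes\bar K((1/t))$ is a direct sum of isoclinic modules. Suppose the powers of $\tau$ were bounded on a nonzero summand. The projection of $M\otimes\bar K$ to it would be bounded, by finite generation over $\bar K[\tau]$. That projection is a nonzero $\bar K[t]$-module, so this is impossible. Thus $\tau^{-1}$ is topologically nilpotent, and $M$ is positive.

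For almost all $\mathfrak p$, the cokernels of $\tau$ and $1-\tau$ on $M\bmod\mathfrak p$ are the $\mathbb F_q$-duals of the Lie algebra and of the group of points over $O_E/\mathfrak p$. The ratio of their Fitting generators is therefore our Euler factor. So the Taelman $L$-value lies in $K^\times L(M^\vee,0)$. ∎

## 5. Relations among periods and real logarithms

A motive, or a difference module over $\bar K(t)$, is *pure of weight $w$* if $\Phi^{(m-1)}\cdots\Phi$ and its inverse have degrees at most $mw+O(1)$ and $-mw+O(1)$, respectively. Every nonzero vector then satisfies $\deg\tau^mv=mw+O(1)$. Purity passes to submodules, quotients and direct sums of equal weight. Weights add in tensor products.

Fix a finite family of motives $M_i$ over $K$, pure of weights $w_i>0$. Assume that each has a matrix $Y_i\in\mathrm{GL}_{r_i}(\mathbb T)$ with $Y_i^{(1)}=\Phi_iY_i$. Put $\Pi_i=Y_i^{(1)}(\theta)$. Comparing $\det Y_i$ with $\omega^{d_i}$ shows that
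$$\det\Pi_i\in\bar K^\times\tilde\pi^{d_i}.\tag{5}$$
Choose $m_i\ge0$ real logarithms of $M_i$, and let $X_i$ be the matrix of their values. Define $P_i$ as in §3.

Put $\mathbb W=\bigoplus_i\operatorname{Mat}_{r_i\times m_i}(\mathbb C)$. Let $\mathbb A$ be the group of pairs $(g,v)$, with $g\in\prod\mathrm{GL}_{r_i}(\mathbb C)$ and $v\in\mathbb W$, acting on $\mathbb W$ by $u\mapsto gu+v$. We identify its elements with block matrices $\begin{pmatrix}g&v\\0&1\end{pmatrix}$.

Let $z_0=(\Pi,X)\in\mathbb A$. Let $Z\subset\mathbb A$ be the zero set of all polynomials over $\bar K$ vanishing at $z_0$. Finally, $\mathfrak G=\operatorname{Gal}(K_\infty^{\rm sep}/K_\infty)$ acts on $\mathbb C$ by isometries.

**Proposition 8.**

(a) We have $Z=\mathcal Gz_0$ for a connected algebraic subgroup $\mathcal G\subset\mathbb A$. Write $\mathcal G_0$ for its image in $\prod\mathrm{GL}_{r_i}$, and $V\subset\mathbb W$ for its subgroup of translations.

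(b) For some $n>0$, the scalars $\mathbf w(\varepsilon)=(\varepsilon^{nw_i})_i$ define a cocharacter of $\mathcal G_0$.

(c) There is $o\in\mathbb W$ such that $P_io_i=0$ for all $i$, and $(g,o-go)\in\mathcal G$ for all $g\in\mathcal G_0$.

(d) For $\sigma\in\mathfrak G$, the matrix $F_\sigma=\sigma(\Pi)\Pi^{-1}$ normalises $\mathcal G_0$ and preserves $V$. Moreover,
$$(1-F_\sigma)(X-o)\in V.$$

*Proof.* **(a)** By (4), we have $z_0=\Psi(\theta)$ for an invertible matrix $\Psi$ over $\mathbb T$ whose columns are the twists of solutions of one effective system.

By Papanikolas [Pa, Theorem 4.2.11], the $\bar K(t)$-Zariski closure of $\Psi$ in the general linear group is a right torsor under a closed subgroup scheme $\Gamma$ defined over $\mathbb F_q(t)$. Regard $\Gamma$ as a $K$-group through $t\mapsto\theta$.

Apply the ABP criterion to sums of tensor products of the columns. Every polynomial relation for $z_0$ then lifts to a relation $Q(t,\Psi)=0$. Hence $Q(t,\Psi\gamma)=0$ for the universal point $\gamma$ of $\Gamma$. Expand this identity in an $\mathbb F_q(t)$-basis of the coordinate ring of $\Gamma$. All denominators lie in $\mathbb F_q[t]$, so we can put $t=\theta$. This proves $z_0\Gamma(\mathbb C)\subset Z$.

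Specialisation cannot increase transcendence degree, so $\dim Z\le\dim\Gamma$. Since $Z$ is irreducible, $Z=z_0\Gamma(\mathbb C)$. Take $\mathcal G=z_0\Gamma(\mathbb C)z_0^{-1}$. Projecting, we also find that $\mathcal G_0\Pi$ is the $\bar K$-Zariski closure of $\Pi$.

**(b)** Give the entries of $Y_i^{(1)}$ weight $w_i$. Their monomials of weight $w$ span a finite-dimensional difference module $\mathcal N_w\subset\operatorname{Frac}\mathbb T$ over $\bar K(t)$, which is pure of weight $w$.

The sum of the $\mathcal N_w$ is direct. Indeed, in a finite sum of nonzero vectors of distinct weights, the term of largest weight dominates after applying $\tau^m$ for large $m$. By the ABP criterion, the ideal of relations for $\Pi$ is therefore weighted homogeneous. This gives (b).

**(c)** For $o\in\mathbb W$, put $D_o(\varepsilon)=(\mathbf w(\varepsilon),\,o-\mathbf w(\varepsilon)o)$. A maximal torus of the preimage of $\mathbf w(\mathbb G_m)$ in $\mathcal G$ maps onto $\mathbf w(\mathbb G_m)$. After replacing $n$ by a multiple, $\mathbf w$ therefore lifts to $\mathcal G$. An action of $\mathbb G_m$ by affine maps has a fixed point, so the lift is $D_o$ for some $o$.

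We claim that
$$\gamma\in\mathbb A\text{ normalises }\mathcal G\quad\Longrightarrow\quad\gamma\cdot o\in o+V.\tag{6}$$
Indeed, $\gamma D_o(\varepsilon)\gamma^{-1}D_o(\varepsilon)^{-1}\in\mathcal G$ is translation by $(1-\mathbf w(\varepsilon))(\gamma\cdot o-o)$. Since $V$ is Zariski closed, we may put $\varepsilon=0$.

Applied to elements of $\mathcal G$, (6) shows that $(g,o-go)\in\mathcal G$ for all $g\in\mathcal G_0$. Now put $b=\Pi^{-1}(X-o)$. A point of $Z$ has the form $(\Pi',X')=(g\Pi,gX+v)$ with $(g,v)\in\mathcal G$. So (6) also gives
$$X'-\Pi'b=go+v\in o+V.\tag{7}$$
This is a closed condition. It therefore holds on the closure $\bar Z$ of $Z$ in the affine space of all pairs of matrices.

The entries of $z_0$ lie in $\mathcal R$, and those of $P_i\Pi_i$ and $P_iX_i$ lie in $\mathfrak a$. By Lemma 7, the latter generate a proper ideal of $\bar K[z_0]$. So $\bar Z$ has a point with $P_i\Pi_i'=0$ and $P_iX_i'=0$ for all $i$.

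At this point, (7) gives an element of $o+V$ killed by all the $P_i$. Replace $o$ by it. This conjugates $D_o$ by an element of $V$, so all the preceding properties persist.

**(d)** Since $\Phi_i$ is defined over $K$, we have $\sigma(Y_i)=Y_i\rho_i$ with $\rho_i\in\mathrm{GL}_{r_i}(\mathbb F_q[t])$. Also $\sigma(X)=X$. Thus $\sigma(z_0)=z_0\hat\rho$, where $\hat\rho=(\rho(\theta),0)$ has entries in $A$.

The $\bar K$-Zariski closure of $\sigma(z_0)$ is both $Z\hat\rho$ and $\sigma(Z)$. Since $\Gamma$ is defined over $K$, this says that $z_0\Gamma\hat\rho=z_0\hat\rho\,\Gamma$. Hence
$$\sigma(z_0)z_0^{-1}=(F_\sigma,\ X-F_\sigma X)$$
normalises $\mathcal G$. The assertions follow from this and (6). ∎

## 6. The groups of Drinfeld modules

Let $\phi$ be a Drinfeld module of rank $r$ over $K$. Its motive is pure of weight $1/r$ [An86]. Its period lattice $\Lambda\subset K_\infty^{\rm sep}$ is stable under $\mathfrak G$. Since $\Lambda$ is discrete,
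$$\Lambda\otimes_AK_\infty\longrightarrow\mathbb C\quad\text{is injective.}\tag{8}$$

For $\varpi\in\Lambda$, let $f_\varpi=\sum_{j\ge0}\exp_\phi(\varpi/\theta^{j+1})t^j$. As $\varpi$ runs over a basis, the columns $(f_\varpi,f_\varpi^{(1)},\dots,f_\varpi^{(r-1)})^{\mathsf T}$ form a matrix $Y$ as in §5. The entries of $\Pi=Y^{(1)}(\theta)$ generate over $\bar K$ the field of periods and quasi-periods [CP, §3.4]. The matrix $\Pi$ identifies $\mathbb C\otimes_A\Lambda$ with $H_\phi=\mathbb C^r$. Under this identification, $F_\sigma$ is $1\otimes\sigma$.

Let $K_\phi=\{\alpha\in\mathbb C:\alpha K\Lambda\subset K\Lambda\}$ be the endomorphism field, and put $e=[K_\phi:K]$. It is a $\mathfrak G$-stable subfield of $K_\infty^{\rm sep}$. By (8), we have $[K_\phi K_\infty:K_\infty]=e$. So $\mathfrak G$ induces $e$ distinct automorphisms of $K_\phi/K$. Hence $H_\phi$ is the sum of $e$ eigenspaces for $K_\phi$, each of dimension $r/e$, and the $F_\sigma$ permute them transitively.

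An endomorphism $\alpha$ acts on the motive by a matrix $B$ over $\bar K[t]$ satisfying $B^{(1)}\Phi=\Phi B$. It gives the relation $B^{(1)}(\theta)\Pi=\Pi A_\alpha$, where $A_\alpha$ is its matrix on $\Lambda$. Therefore the group $\mathcal G_\phi$ attached to $\Pi$ centralises $K_\phi$.

Chang and Papanikolas proved that the periods and quasi-periods have transcendence degree $r^2/e$ over $\bar K$ [CP, Theorems 1.2.2 and 3.5.4]. Consequently
$$\mathcal G_\phi=\mathrm{GL}_{r/e}\times\dots\times\mathrm{GL}_{r/e},\tag{9}$$
with one factor for each eigenspace.

From now on, the family in §5 consists of:

* the motives of $\phi_1,\dots,\phi_k$, with no logarithms;
* the motives $M(0),\dots,M(s)$, for $M$ as in Theorem 1;
* finitely many positive rank one motives.

For $M(0)$ use the logarithms of Proposition 6(a). For the other $M(j)$ and the rank one motives, use those of Proposition 6(b).

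If $S$ has degree $n_i$ in the $i$-th factor, then $M(j)$ is pure of weight $w+j$, where $w=\sum n_i/r_i>0$. We take $\omega^jS(Y_1,\dots,Y_k)$ as its solution matrix.

By (5), the determinant on $H_{\phi_i}$ defines a character $c$ of $\mathcal G_0$ independent of $i$. The group $\mathcal G_0$ acts in the block $M(j)$ by $c^jS$, and in the rank one blocks by powers of $c$. It thus embeds in $\prod\mathcal G_{\phi_i}$, and it maps onto each factor. Its unipotent radical maps trivially to each factor, so $\mathcal G_0$ is reductive.

Fix a maximal torus $\mathcal T$ of $\mathcal G_0$. We write characters additively.

**Lemma 9.** Let $I$ be a representation of $\mathcal G_0$ on which $g$ and $F_\sigma gF_\sigma^{-1}$ act identically, for all $g$ and $\sigma$. Then all weights of $\mathcal T$ on $I$ lie in $\mathbb Qc$.

*Proof.* Let $\mathcal S$ be an almost simple factor of the derived group of $\mathcal G_0$. It maps onto a factor $\mathrm{SL}_{r/e}$ in (9), with $r/e\ge2$, for some $\phi=\phi_i$.

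Some $F_\sigma$ does not centralise that factor. If $e>1$, this follows from transitivity on the eigenspaces. If $e=1$ and it failed, every $\sigma$ would act on $\Lambda$ by a scalar. Ratios of periods would then lie in $K_\infty$, contradicting (8).

Fix such a $\sigma$. If $F_\sigma\mathcal SF_\sigma^{-1}\ne\mathcal S$, these two factors commute and have the same image in $\mathrm{GL}(I)$. That image is commutative, hence trivial. If the factors are equal, the commutators $F_\sigma gF_\sigma^{-1}g^{-1}$, for $g\in\mathcal S$, form an infinite subset of $\mathcal S$ acting trivially. Again $\mathcal S$ acts trivially.

Thus the derived group acts trivially. The weights of $I$ are then characters of $\mathcal G_0$, invariant under all $F_\sigma$.

The connected centre of $\mathcal G_0$ acts by a scalar on each eigenspace in each $H_{\phi_i}$, and faithfully on their sum. So the determinants on these eigenspaces span the rational character space of $\mathcal G_0$. For each $i$, they are permuted transitively by $\mathfrak G$ and their sum is $c$. Averaging over the resulting finite permutation group shows that every invariant character lies in $\mathbb Qc$. ∎

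## 7. Algebraic independence

*Proof of Theorem 1.* Fix $s\ge1$ and a family as in §6. Let $X_s$ be the square matrix of logarithm values for $M(s)$. Then $L(M^\vee,s)\in K^\times\det X_s$, so $X_s$ is invertible. Also $o_s=0$, because the matrix of $M(s)$ vanishes at $t=\theta$.

We prove that $\det X_s$ is transcendental over the field generated by $\bar K$, all entries of $\Pi$, and all the other blocks of $X$. Since $s$ and the rank one motives are arbitrary, this and Theorem 3 prove the theorem.

**Step 1: choice of a weight.** For a character $\mu$ of $\mathcal T$, let $\bar\mu$ be its image in $(X^*(\mathcal T)\otimes\mathbb R)/\mathbb Rc$.

By (9), $\mathcal T$ maps onto a maximal torus of each $\mathrm{GL}(H_{\phi_i})$. Its weights $\alpha_1,\dots,\alpha_{r_i}$ on $H_{\phi_i}$ are therefore linearly independent, with sum $c$.

Choose $i$ such that $S$ is nontrivial on $\mathrm{SL}_{r_i}$. By Weyl symmetry, two weights of $S$ differ by a nonzero multiple of some $\alpha_j-\alpha_l$ with $j\ne l$. Hence $S$ has a weight with nonzero image. Fix a norm on the quotient space, and choose a weight $\mu$ of $S$ for which $\bar\mu$ is nonzero and of least norm.

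Let $H$ be the column space of the block $M(s)$. Let $\mathbf e$ be the projector onto its weight space of weight $\mu+sc$. Let $\mathbf e$ act on $\mathbb W$ by left multiplication in this block and by zero in all others.

**Step 2: $\mathbf eV\subset V$.** Suppose that $\nu$ is a weight occurring in $\mathbb W$ and that
$$p^a(\mu+sc)=p^b\nu\qquad(a,b\ge0).$$
Then $\bar\nu\ne0$. So $\nu=\mu'+jc$ occurs in some block $M(j)$ with $j\le s$, where $\mu'$ is a weight of $S$. From $p^a\bar\mu=p^b\bar\mu'$ and minimality, we get $b\le a$.

Pairing with the central cocharacter $\mathbf w$ gives $p^a(w+s)=p^b(w+j)$. Hence $b\ge a$. It follows that $a=b$, $j=s$ and $\nu=\mu+sc$.

A closed subgroup of a vector group is defined by additive polynomials. Since $V$ is $\mathcal T$-stable, these can be chosen to be $\mathcal T$-eigenvectors. Each is a linear combination of $p$-power powers of weight coordinates. By what we just proved, it involves either only coordinates of $\mathbf e\mathbb W$ or none of them. Thus $\mathbf eV\subset V$.

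**Step 3: a translation that changes the determinant.** Let $V'$ be the set of elements of $V$ supported in the block $M(s)$. It is a linear subspace, because it is a subgroup stable under $\mathbf w$.

Let $R\subset\operatorname{End}(H)$ be the linear span of the group generated by $\mathcal G_0$ and the $F_\sigma$. Then $\mathbf e\in R$, and $V'$ is a left $R$-module. Apply this group, and then $\mathbf e$, to the elements of $V$ given by Proposition 8(d). By Step 2 we obtain
$$R\,\mathbf e\,R\,(1-F_\sigma)\subset V'X_s^{-1}\qquad(\sigma\in\mathfrak G).\tag{10}$$

Suppose every element of $V'X_s^{-1}$ is nilpotent. Then the left ideals in (10) lie in the Jacobson radical of $R$. Choose a composition factor $I$ of the $R$-module $H$ with $\mathbf eI\ne0$.

The submodule $R(1-F_\sigma)I$ is killed by $\mathbf e$. It is therefore proper, hence zero. So every $F_\sigma$ acts trivially on $I$. Lemma 9 now gives $\mu+sc\in\mathbb Qc$, contrary to the choice of $\mu$.

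Hence there is a non-nilpotent matrix $u$ with $uX_s\in V'$.

**Step 4: conclusion.** For any $\varepsilon\in\mathbb C$, replace $X_s$ by $(1+\varepsilon u)X_s$ and leave every other coordinate of $z_0$ fixed. The resulting point lies in $Z$. Its determinant in the block $M(s)$ is $\det(1+\varepsilon u)\det X_s$, which takes infinitely many values.

Suppose $\det X_s$ were a root of a nonzero polynomial whose coefficients are $\bar K$-polynomials in the other coordinates. This relation holds on $Z$, so all these values would be roots. That is impossible. ∎

*Proof of Corollary 2.* The denominators in (1) are nonzero $L$-values of rank one motives. By Theorem 1, the values at $s\ge1$ of each quotient are algebraically independent over the field generated by $\bar K$ and its value at $0$. It remains to prove that the value at $0$ is transcendental. When there is no denominator, this is Theorem 3.

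Otherwise, write the denominator as $L(A,\chi,j)$, with $j=2$ or $j=1$. Include its motive in the family, and let $X_*\ne0$ be its logarithm value. If the quotient were algebraic, Proposition 6 would give a relation
$$\det D(X_0)=\beta X_*,\qquad\beta\in\bar K^\times,\tag{11}$$
where $X_0$ is the block belonging to $M=M(0)$.

Let $\nu$ be a cocharacter of $\mathcal G_0$ that is polynomial in $\varepsilon$ and preserves the image of the matrix $\Phi(\theta,\theta)$ of $M$. Write $P\nu(\varepsilon)=B(\varepsilon)P$ in the block $M$. By Proposition 8(c), relation (11) remains true when $X$ is replaced by $o+\nu(\varepsilon)(X-o)$.

Since $Po_0=0$, the first $\delta$ rows of $D$ become $B(\varepsilon)PX_0$. The other entries are polynomials in $\varepsilon$. Since $o_*=0$, the right side becomes $\beta\,c(\nu(\varepsilon))^jX_*$. Therefore
$$\det B(\varepsilon)\ \text{ divides }\ c(\nu(\varepsilon))^j\quad\text{in }\mathbb C[\varepsilon].\tag{12}$$

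For $\phi\otimes\psi$ with $r=\ell$, take $\nu=\mathbf w$. Here $\delta=r^2-(r-1)^2=2r-1$, $w=2/r$ and $j=2$. Then (12) says that $2(2r-1)/r\le2$, which is false for $r\ge2$.

For the two squares, let $H'\subset H_\phi$ be the image of $\Phi_\phi(\theta,\theta)$. It is a hyperplane. The identities $B^{(1)}\Phi_\phi=\Phi_\phi B$ for endomorphism matrices show that it is stable under $K_\phi$. Choose a complementary line inside an eigenspace of $K_\phi$.

Let $\nu(\varepsilon)$ act by $1$ on $H'$ and by $\varepsilon$ on this line. By (9), it is a cocharacter of $\mathcal G_0\cong\mathcal G_\phi$, and $c(\nu(\varepsilon))=\varepsilon$.

For $\operatorname{Sym}^2\phi$, we have $\det B(\varepsilon)=\varepsilon^{r+1}$ and $j=2$. For $\wedge^2\phi$ with even $r\ge4$, we have $\det B(\varepsilon)=\varepsilon^{r-1}$ and $j=1$. Both contradict (12). ∎

## References

* [An86] G. W. Anderson, *$t$-motives*, Duke Math. J. 53 (1986).
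* [An00] G. W. Anderson, *An elementary approach to $L$-functions mod $p$*, J. Number Theory 80 (2000).
* [ABP] G. W. Anderson, W. D. Brownawell, M. A. Papanikolas, *Determination of the algebraic relations among special $\Gamma$-values in positive characteristic*, Ann. of Math. 160 (2004).
* [ANT20] B. Anglès, T. Ngo Dac, F. Tavares Ribeiro, *On special $L$-values of $t$-modules*, Adv. Math. 372 (2020).
* [ANT22] B. Anglès, T. Ngo Dac, F. Tavares Ribeiro, *A class formula for admissible Anderson modules*, Invent. Math. 229 (2022).
* [CGL] X. Caruso, Q. Gazda, A. Lucas, *A class formula for effective Anderson motives*, arXiv:2609.17321.
* [CEP] C.-Y. Chang, A. El-Guindy, M. A. Papanikolas, *Log-algebraic identities on Drinfeld modules and special $L$-values*, J. Lond. Math. Soc. 97 (2018).
* [CP] C.-Y. Chang, M. A. Papanikolas, *Algebraic independence of periods and logarithms of Drinfeld modules*, J. Amer. Math. Soc. 25 (2012).
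* [CY] C.-Y. Chang, J. Yu, *Determination of algebraic relations among special zeta values in positive characteristic*, Adv. Math. 216 (2007).
* [Fa] J. Fang, *Special $L$-values of abelian $t$-modules*, J. Number Theory 147 (2015).
* [GG] O. Gezmiş, N. Green, *Mellin transform formulas for special values of Goss $L$-functions*, arXiv:2611.09821.
* [GN] O. Gezmiş, C. Namoijam, *On the transcendence of special values of Goss $L$-functions attached to Drinfeld modules*, arXiv:2110.02569.
* [GND] N. Green, T. Ngo Dac, *Algebraic relations among Goss's zeta values on elliptic curves*, arXiv:2004.08461.
* [Hu] W.-C. Huang, *Tensor products of Drinfeld modules and convolutions of Goss $L$-series*, arXiv:2308.06340.
* [LP] B. A. Lutes, M. A. Papanikolas, *Algebraic independence of values of Goss $L$-functions at $s=1$*, arXiv:1105.6341.
* [Pa] M. A. Papanikolas, *Tannakian duality for Anderson–Drinfeld motives and algebraic independence of Carlitz logarithms*, Invent. Math. 171 (2008).
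* [Se] J.-P. Serre, *Endomorphismes complètement continus des espaces de Banach $p$-adiques*, Publ. Math. IHÉS 12 (1962).
* [Ta] L. Taelman, *Special $L$-values of Drinfeld modules*, Ann. of Math. 175 (2012).
* [Ye] J. Ye, *On the transcendence of twisted special $L$-values at non-negative integers in characteristic $p$*, arXiv:2607.26416.
* [Yu] J. Yu, *Transcendence and special zeta values in characteristic $p$*, Ann. of Math. 134 (1991).
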